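\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Li}{{\rm Li}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fk}{{\mathfrak k}}

\begin{document}

\title{Real periods, Rolle's theorem, and exceptional points of polylogarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\begin{abstract}
We find all algebraic numbers at which the motivic multiple polylogarithms in one variable satisfy an unexpected relation, of any weight. There are 23 of them: the orbits of
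$$
-1,\qquad e^{2\pi i/3},\qquad i,\qquad e^{\pi i/3},\qquad \frac{\sqrt5-1}{2}
$$
under the automorphisms of $\PP^1-\{0,1,\infty\}$.

For any curve over a number field we prove a form of the motivic Zilber--Pink conjecture which is uniform in the weight. Once the weight one extension classes are confined to a group of finite rank, a single finite set contains the atypical points of all families of mixed Tate motives on the curve.

Over a base of any dimension, we show that the special subvarieties of such a family, isolated points included, are defined over $\overline\Q$ and are permuted by the Galois group.
\end{abstract}

\section{Introduction: the problem, definitions, and results}

\subsection{A motivation: special values of polylogarithms}

At a few algebraic points polylogarithms satisfy identities which do not come from functional equations. The known examples form a short list, and the same points reappear in one weight after another. We explain why, beginning with weight two.

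\paragraph{1. The dilogarithm.} Euler and Landen evaluated $\Li_2$ at $-1$, at $1/2$, and at points related to the golden ratio $\varphi=(1+\sqrt5)/2$, see \cite{Z}. For example,
\begin{equation}\label{landen}
\Li_2(\varphi^{-1})=\frac{\pi^2}{10}-\log^2\varphi,\qquad
\Li_2(-\varphi)=-\frac{\pi^2}{10}-\log^2\varphi .
\end{equation}
Such an evaluation at $x$ has a motivic origin when two conditions hold. First, some function $u=t^a(1-t)^b$, $(a,b)\ne(0,0)$, equals $1$ at $x$. Second, the Bloch--Wigner function ${\cal L}_2$ vanishes at all conjugates of $x$.

These conjugates lie on the closed real curve $|u|=1$. Write $t\wedge(1-t)=y\wedge u$, where $y$ is a monomial in $t$ and $1-t$ with rational exponents. Along the curve we have
$$
d{\cal L}_2=\log|y|\;d\arg u .
$$
The function $\log|y|$ has just two zeros there, namely $e^{\pm\pi i/3}$. So Rolle's theorem bounds the number of zeros of ${\cal L}_2$, and with it the degree of $x$.

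\paragraph{2. Higher weights.} Weight three brings new points. If $x$ is a root of unity of order $2$, $3$, $4$ or $6$, then
\begin{equation}\label{tri}
\Li_3(x)-q\,\zeta(3)\in(2\pi i)^3\Q,\qquad
q=-\tfrac34,\ -\tfrac49,\ -\tfrac3{32},\ \tfrac13\ \ \mbox{respectively}.
\end{equation}
Multiple polylogarithms at these roots of unity were studied by Deligne \cite{D}, and at the golden ratio by Broadhurst \cite{Br}. The number of independent functions grows exponentially with the weight, so each weight could in principle contribute new points. This leads to the following problem.

\vskip 2mm
{\it Find all algebraic points at which an unexpected relation of some weight occurs.}
\vskip 2mm

We show that a relation of weight $m$ produces a function on the curve $|u|=1$ whose derivative of order $m-1$ is a multiple of $\log|y|$. On an interval, each use of Rolle's theorem costs one zero. On a circle it costs nothing. This is why our results do not depend on $m$.

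\subsection{Tate variations and their groups}

A {\it graded group} is a unipotent algebraic group $U$ over $\Q$ with a graded Lie algebra $\fu=\oplus_{n\ge1}\fu_n$. All subgroups below are graded and defined over $\Q$. A {\it character} is a homomorphism to ${\mathbb G}_a$ which is homogeneous for the grading. Thus $\fu_1^*$ is the space of characters of degree one.

Let $X$ be a smooth geometrically connected variety over a number field $k$. An embedding $\sigma:k\to\C$ gives a complex manifold $X_\sigma$. Put ${\cal O}(X)^*_\Q={\cal O}(X)^*\otimes\Q$, and write this group additively. For its element $f$, the function $\log f$ is defined modulo $2\pi i\Q$. We say that $f$ is {\it torsion at $x$} if $\log f(x)\in2\pi i\Q$.

\begin{definition}
A Tate variation on $X$ consists of a graded group $U$, a linear map $\kappa:\fu_1^*\to{\cal O}(X)^*_\Q$, and for each $\sigma$ a period map $X_\sigma\to U(\C)/U(\Q)$. On the universal cover of $X_\sigma$ the period map must lift to a holomorphic map $P$ with values in $U(\C)$, such that $f(P)=\log\kappa(f)/2\pi i$ for $f\in\fu_1^*$, and
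\begin{equation}\label{ode}
dP\cdot P^{-1}=\frac1{2\pi i}\,d\log\kappa\ \in\ \fu_1\otimes\Omega^1 .
\end{equation}
The maps $P\gamma$, $\gamma\in U(\Q)$, are called the branches of $P$.
\end{definition}

The Hodge realisations of a family of mixed Tate motives form a Tate variation. Here $P$ is the normalised period matrix, $U(\Q)$ accounts for the splittings of the weight filtration, and (\ref{ode}) is Griffiths transversality. We take this description of Hodge--Tate variations from Goncharov \cite[Section 2.2]{G}.

We say that a coset in $U(\C)/U(\Q)$ {\it lies in} a subgroup $H$ if it has a representative in $H(\C)$. Any set of cosets lies in a smallest subgroup, called its {\it group}, see Lemma \ref{group}. For one coset this is the unipotent radical of the Mumford--Tate group.

\begin{definition}
The generic group $U_X$ is the group of the periods at all points of all $X_\sigma$. For $x\in X(\overline k)$, the group $U_x\subset U_X$ is the group of the periods at the conjugates of $x$, in all $X_\sigma$.
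\end{definition}

If the fiber at $x$ comes from a mixed Tate motive over $k(x)$, then $U_x$ is the unipotent radical of its motivic Galois group \cite[Proposition 2.14]{DG}. We use this only to translate our theorems into statements about motives.

\subsection{Exceptional points}

Let $X$ be a curve. A point $x$ is {\it atypical} if $U_x$ has codimension at least two in $U_X$. If $x$ is not atypical, then $U_x$ is either $U_X$ or the kernel of a character of degree one, see Lemma \ref{one}. So at such a point the only new relation is one linear relation between logarithms.

The Zilber--Pink conjecture, in its motivic form, predicts that a given family has finitely many atypical points. We consider all families together. Fix a finite dimensional subspace $V\subset{\cal O}(X)^*_\Q$.

\begin{definition}
A point $x\in X(\overline k)$ is $V$-exceptional if it is atypical for at least one Tate variation on $X$ whose map $\kappa$ takes values in $V$.
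\end{definition}

No bound is imposed on the dimension of $U$ or on its weights.

\begin{theorem}\label{A}
Let $X=\PP^1-\{0,1,\infty\}$ over $\Q$, and let $V$ be spanned by $t$ and $1-t$. Then there are exactly $23$ exceptional points. They form the orbits of
$$
-1,\qquad e^{2\pi i/3},\qquad i,\qquad e^{\pi i/3},\qquad \varphi^{-1}
$$
under ${\rm Aut}(X)=S_3$, of sizes $3,6,6,2,6$.
\end{theorem}

Let $L(x)=\sum_wL_w(x)\,w$ be the generating series of the motivic iterated integrals of $d\log t$ and $d\log(1-t)$ along a path from the tangent vector $\partial/\partial t$ at $0$ to $x$. The sum is over words in two letters $e_0,e_1$. By the shuffle relations, every $L_w$ is a polynomial in those indexed by Lyndon words.

\begin{corollary}\label{indep}
Let $x\in\overline\Q-\{0,1\}$ be none of the $23$ points. Then the $L_w(x)$, for all Lyndon words $w$ of length at least two, are algebraically independent over the field generated by the motivic versions of $2\pi i$, $\log x$, $\log(1-x)$ and the multiple zeta values.
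\end{corollary}

\begin{theorem}\label{B}
For any smooth geometrically connected curve $X$ over a number field, and any finite dimensional $V\subset{\cal O}(X)^*_\Q$, the set of $V$-exceptional points is finite.
\end{theorem}

Denote by $\{z\}_m$ the motivic $m$-logarithm modulo products, and by ${\cal L}_m$ Zagier's single valued $m$-logarithm.

\begin{corollary}\label{ladder}
Let $f_1,\dots,f_r:X\to\PP^1-\{0,1,\infty\}$ be morphisms over $k$ from a curve $X$. There is a finite set $E\subset X(\overline k)$ with the following property. If $x\notin E$ and $\sum n_i\{f_i(x)\}_m=0$ for some $m\ge2$ and some $n_i\in\Q$, then $\sum n_i{\cal L}_m(f_i)=0$ identically on every $X_\sigma$.
\end{corollary}

\subsection{Special subvarieties}

Now let $X$ have any dimension, and fix one embedding $\sigma$. An irreducible subvariety of $X_\sigma$ is {\it special} if it is maximal among those with the same generic Mumford--Tate group. Choose units $f_1,\dots,f_r$ which form a basis of the image of $\kappa$.

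\begin{theorem}\label{C}
The special subvarieties of a Tate variation are the irreducible components of the preimages of torsion cosets under $(f_1,\dots,f_r):X\to{\mathbb G}_m^r$. In particular they are defined over $\overline k$, and their conjugates over $k$ are special.
\end{theorem}

\paragraph{Earlier work.} The Zilber--Pink conjecture for variations of mixed Hodge structures was formulated by Klingler \cite{K} and strengthened by Baldi, Klingler and Ullmo \cite{BKU}. We use the stronger notion of atypicality. The geometric part of the conjecture is a theorem of Baldi and Urbanik \cite{BU}, and Klingler and Tayou \cite{KT} treat bases which are not defined over $\overline\Q$. Neither result controls algebraic points of a curve over a number field. For the density of Hodge generic algebraic points see \cite{BBU}. Absolutely special subvarieties were introduced by Kreutz \cite{Kr}.

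In weight one, Theorem \ref{B} is Maurin's theorem \cite{M}, which we use. The last assertion of Theorem \ref{C} is conjectured for all variations of geometric origin. In the pure case Klingler, Otwinowska and Urbanik \cite{KOU} prove it for a large class of positive dimensional subvarieties, and reduce the question of the field of definition to special points. Our short proof rests on the rigidity of unipotent variations, familiar from Hain and Zucker \cite{HZ}.

Counting zeros by Rolle's theorem along a real curve is in the spirit of Khovanskii \cite{Kh}. Equidistribution for real limits of integral relations was used by DeMarco and Mavraki \cite{DM} for elliptic surfaces.

\paragraph{What is not proved.} The group $U_x$ takes all conjugates of $x$ into account. We do not prove Theorems \ref{A} and \ref{B} for the Mumford--Tate group of a single conjugate. That version would include the irrationality of ${\rm Re}\,\Li_3(e^{2\pi i/N})/\zeta(3)$ for all large $N$. Similarly, Corollary \ref{indep} transfers to complex numbers only under Grothendieck's period conjecture.

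\paragraph{Plan of the paper.} Section 2 establishes the formal properties of the groups, and Theorem \ref{C}. Section 3 contains the main construction. Section 4 deduces Theorem \ref{A}, with no further input. Section 5 proves Theorem \ref{B}.

\section{Period matrices and special subvarieties}

\begin{lemma}\label{group}
i) Every subset $E\subset U(\C)/U(\Q)$ lies in a smallest subgroup $H$.

ii) A character $\chi$ of $U$ vanishes on $H$ if and only if it takes rational values on the representatives of $E$.
\end{lemma}

\begin{proof}
i) It suffices to show that a coset lying in $H_1$ and in $H_2$ lies in $H_1\cap H_2$. Let $h_1=h_2\gamma$, with $h_i\in H_i(\C)$ and $\gamma\in U(\Q)$. The variety $\{(a,b)\in H_1\times H_2: a=b\gamma\}$ is then a torsor under the unipotent group $H_1\cap H_2$. So it has a rational point $(a,b)$. The element $h_1a^{-1}=h_2b^{-1}$ is the required representative.

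ii) If $\chi\ne0$, then $\chi:U(\Q)\to\Q$ is onto. Hence a coset lies in $\ker\chi$ exactly when $\chi$ is rational on it.
\end{proof}

\begin{lemma}\label{spread}
Let $Z\subset X_\sigma$ be an irreducible subvariety, and $H$ a subgroup such that $\kappa(f)$ is constant on $Z$ for all $f\in\fh_1^\perp\subset\fu_1^*$. If a branch of $P$ is in $H(\C)$ at one point of $Z$, it stays in $H(\C)$ along every piecewise smooth path in $Z$.
\end{lemma}

\begin{proof}
On such a path the right hand side of (\ref{ode}) takes values in $\fh\otimes\C$.
\end{proof}

\paragraph{Proof of Theorem \ref{C}.} Let $H_Z$ be the group of the periods at the points of an irreducible subvariety $Z$. There are countably many subgroups, so $H_Z$ is also the group at a very general point of $Z$. By Lemma \ref{group}, the annihilator of its degree one part is
$$
W_Z=\{f\in\fu_1^*\ :\ \kappa(f)\ \mbox{is torsion on}\ Z\}.
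$$
Let $Z\subset Z'$. If $H_Z=H_{Z'}$, then $W_Z=W_{Z'}$. The converse follows from Lemma \ref{spread}, applied to $Z'$ and $H_Z$. So $Z$ is special if and only if it is maximal with given $W_Z$. This says that $Z$ is a component of the preimage of a torsion coset. \qed

\vskip 2mm
The same lemmas show that $\kappa$ factors through an injection $\fu_{X,1}^*\to{\cal O}(X)^*_\Q$, and that for each $\sigma$ some branch of $P$ takes values in $U_X(\C)$. So we may, and in Section 3 will, assume that
\begin{equation}\label{norm}
U=U_X,\qquad \fu_1^*\subset V .
\end{equation}
Denote by $V_x\subset V$ the subspace of elements which are torsion at $x$.

\begin{lemma}\label{one}
Assume (\ref{norm}). The annihilator of $\fu_{x,1}$ is $V_x\cap\fu_1^*$. If it is zero, then $U_x=U$. Consequently, if $U_x$ has codimension at most one, then $\fu_{x,n}=\fu_n$ for all $n\ge2$.
\end{lemma}

\begin{proof}
The first claim is Lemma \ref{group}ii). For the second, apply Lemma \ref{spread} to $H=U_x$ and $Z=X_\sigma$, noting that each $X_\sigma$ contains a conjugate of $x$. So if $U_x\neq U$, then already $\fu_{x,1}\ne\fu_1$. This gives the last claim.
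\end{proof}

\section{A construction: exceptional point $\to$ chain of real periods}

From now on $X$ is a curve, $\overline X$ is its smooth completion, and $D$ is the set of geometric points of $\overline X-X$. Choose a local parameter $z_p$ over $\overline k$ at each $p\in D$. Taking the leading coefficient gives a linear map $\ell_p:V\to\overline k^*\otimes\Q$. We extend $\ord_p$, $\ell_p$ and $\log|\cdot|$ by linearity to $V_\R=V\otimes\R$.

\begin{definition}
A pair $u,y\in V_\R$ is tempered if the divisors of $u$ and $y$ are linearly independent, and
\begin{equation}\label{tame}
\ord_p(u)\,\ell_p(y)=\ord_p(y)\,\ell_p(u)\quad\mbox{in}\ \ \overline k^*\otimes\R,\qquad\mbox{for all}\ p\in D .
\end{equation}
\end{definition}

For rational $u,y$, condition (\ref{tame}) says that the tame symbols of $\{u,y\}$ are roots of unity. The term is borrowed from \cite{RV}.

\paragraph{The circles.} Let $u$ be a nonconstant unit on $X$. The set $\Gamma=\{|u|=1\}\subset\overline X_\sigma$ is a finite graph, oriented by $\arg u$. At a point where $u$ has ramification index $r$, there are $r$ incoming and $r$ outgoing edges. Match them in any way. We get a finite disjoint union of circles $\widetilde\Gamma$, with local coordinate $\arg u/2\pi$, and a surjection $\widetilde\Gamma\to\Gamma$. A point of ramification index $r$ has $r$ preimages.

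Let $F\subset\widetilde\Gamma$ be the preimage of $D$. For $y\in V$ put
$$
n_\sigma(u,y)=\#F+\#\pi_0\{z\in\widetilde\Gamma-F\ :\ |y(z)|=1\}.
$$

\begin{proposition}\label{main}
Let $x$ be $V$-exceptional, with $\dim V_x\le1$. Then $V_x$ is spanned by a nonconstant unit $u$, and there is $y\in V$ such that:

i) The pair $(u,y)$ is tempered.

ii) For each $\sigma$, at most $n_\sigma(u,y)$ of the conjugates of $x$ in $X_\sigma$ satisfy $|y|\ne1$.
\end{proposition}

We need a version of Rolle's theorem. Let $N(f)$ be the number of connected components of the zero set of $f$.

\begin{lemma}\label{rolle}
Let $f$ be a continuous real function on a circle, with a continuous derivative $f'$ on the complement of a finite set $F$. Then $N(f)\le N(f')+\#F$.
\end{lemma}

\begin{proof}
The right hand side is positive, since $f$ has a maximum. Take $n\ge2$ zeros of $f$ in different components. They cut the circle into $n$ arcs. On each arc $|f|$ has a positive maximum at an interior point $c$. Either $c\in F$, or $f'(c)=0$. In the second case $f$ is a nonzero constant on the component of $\{f'=0\}$ through $c$, so this component is inside the arc. Hence $n\le N(f')+\#F$.
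\end{proof}

\paragraph{Proof of Proposition \ref{main}.} Choose a variation satisfying (\ref{norm}) for which $x$ is atypical.

\paragraph{Step 1. A chain of periods.} By Lemma \ref{one}, $V_x$ is a line in $\fu_1^*$. Choose a unit $u$ which spans it. It is nonconstant, since a constant which is torsion at $x$ is zero in $V$.

Let $K\subset U$ be the kernel of the character $u$. Then $U_x$ is a proper subgroup of $K$, with the same degree one part. A proper subalgebra of a nilpotent Lie algebra does not surject onto its abelianisation. So there is a nonzero functional $\xi$ on $A=\fk/[\fk,\fk]$, homogeneous of some degree $m\ge2$, which vanishes on $\fu_x$.

Pick $e\in\fu_1$ on which the character $u$ equals $1$. Let $T$ be the operator ${\rm ad}\,e$ on $A$. Write the elements of $U/[K,K]$ as $(\alpha,s)=\exp(\alpha)\exp(se)$, where $\alpha\in A$. Then
$$
(\alpha,s)(r,q)=(\alpha+\exp(sT)r,\ s+q),\qquad
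dP\cdot P^{-1}=d\alpha-T\alpha\,ds+e\,ds .
$$
For $1\le j\le m$, set $\xi_j=\xi\circ T^{m-j}$, a functional of degree $j$, and $\alpha_j=\xi_j(\alpha)$. Let $y\in\fu_1^*$ be the functional which equals $\xi_1$ on $\fk_1$ and vanishes on $e$. The right hand side of (\ref{ode}) has degree one. Therefore
\begin{equation}\label{chain}
s=\frac{\log u}{2\pi i},\qquad\alpha_1=\frac{\log y}{2\pi i},\qquad d\alpha_j=\alpha_{j-1}\,ds\quad(2\le j\le m).
\end{equation}
A change of branch, in particular continuation along a loop, has the form
\begin{equation}\label{branch}
s\longmapsto s+q,\qquad\alpha_j\longmapsto\alpha_j+\sum_{i=0}^{j-1}\frac{s^i}{i!}\,r_{j-i},\qquad q,r_1,\dots,r_m\in\Q .
\end{equation}
At each conjugate of $x$ some branch is in $U_x(\C)$. For this branch, at that point,
\begin{equation}\label{vanish}
s=0,\qquad\alpha_m=0 .
\end{equation}

\paragraph{Step 2. The chain reaches weight one.} We claim that $y\ne0$. Otherwise let $j\ge2$ be the least index with $\xi_j\ne0$. Since $\xi_j\circ T=0$, the functional $\xi_j$ extends to a nonzero character of $U$. Its value on $P$ is $\alpha_j$. By (\ref{chain}), on $X_\sigma$ this is a constant $c_\sigma$.

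If $j=m$, then $c_\sigma\in\Q$ by (\ref{branch}) and (\ref{vanish}). If $j<m$, then $\alpha_{j+1}=c_\sigma s+{\rm const}$. Going around a zero of $u$ of order $\mu$ adds $\mu c_\sigma$ to this function. By (\ref{branch}) the increment is $r_{j+1}+sr_j$. As $s$ is not constant, $r_j=0$, and again $c_\sigma\in\Q$.

So a nonzero character of $U_X$ is rational on all periods. This contradicts Lemma \ref{group}ii).

\paragraph{Step 3. The pair $(u,y)$ is tempered.} Fix an embedding $\overline k\subset\C$ and a point $p\in D$. Put $\mu=\ord_pu$, $\nu=\ord_py$ and $\lambda=\log z_p/2\pi i$. Then
$$
s=\mu\lambda+\phi,\qquad\alpha_1=\nu\lambda+\psi,
$$
where $\phi$ and $\psi$ are holomorphic at $p$. A small loop around $p$ adds $\nu$ to $\alpha_1$. To $\alpha_2$ it adds
$$
\oint\alpha_1\,ds=\nu s+\frac{\mu\nu}2+\mu\psi(p)-\nu\phi(p).
$$
Comparing with (\ref{branch}), we get $\mu\psi(p)-\nu\phi(p)\in\Q$. This is (\ref{tame}).

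Suppose that the divisors are dependent. Then $y=cu+d$ in $V$, where $c\in\Q$ and $d$ is a constant. Condition (\ref{tame}) at a zero of $u$ gives $d=0$. Evaluating the characters $y=cu$ on $e$ gives $c=0$. This contradicts Step 2, and proves i).

\paragraph{Step 4. Real periods on the circles.} On $\Gamma$ the function $s$ is real. So by (\ref{branch}) the functions
$$
R_j={\rm Im}\,\alpha_j
$$
do not depend on the branch, and are single valued on $\widetilde\Gamma-F$. By (\ref{chain}),
\begin{equation}\label{real}
R_1=-\frac{\log|y|}{2\pi},\qquad\frac{dR_j}{ds}=R_{j-1}\quad(2\le j\le m).
\end{equation}
These equations hold at the preimages of ramification points too, by continuity of the $R_j$.

Let $p\in D\cap\Gamma$. Then $s$ is holomorphic at $p$. Induction on $j$ in (\ref{chain}) gives
$$
\alpha_j=\nu\,\frac{(s-s(p))^{j-1}}{(j-1)!}\,\lambda+\mbox{a function holomorphic at $p$}.
$$
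Hence for $j\ge2$ the function $R_j$ has one and the same limit along all edges of $\Gamma$ at $p$. So it is continuous on $\widetilde\Gamma$. It follows that for $j\ge3$ equation (\ref{real}) holds on all of $\widetilde\Gamma$.

\paragraph{Step 5. Counting zeros.} Apply Lemma \ref{rolle} on each circle. The set $F$ is needed only for $R_2$. We get
$$
N(R_m)\le N(R_{m-1})\le\dots\le N(R_2)\le N(R_1)+\#F=n_\sigma(u,y).
$$
The conjugates of $x$ lie on $\Gamma$, and by (\ref{vanish}) they are zeros of $R_m$. If $R_m$ vanishes on an arc of positive length, then by (\ref{real}) so does $R_1$, away from $F$. Therefore each preimage of a conjugate with $|y|\ne1$ is by itself a component of the zero set of $R_m$. This proves ii). \qed

\section{The projective line minus three points}

\subsection{Proof of Theorem \ref{A}}

\paragraph{There are no other exceptional points.} The equations $|t|=|1-t|=1$ have just two solutions, $\omega^{\pm1}$, where $\omega=e^{\pi i/3}$. Let $x\ne\omega^{\pm1}$ be exceptional. Then $\dim V_x\le1$, so Proposition \ref{main} applies. It gives a basis $u,y$ of $V$, where $u=\pm t^a(1-t)^b$.

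The condition $|u|=|y|=1$ holds only at $\omega^{\pm1}$. In particular $|y|\ne1$ at every conjugate of $x$. The zeros of
$$
d\log u=\frac{a-(a+b)t}{t(1-t)}\,dt
$$
are real, so $u$ is unramified at $\omega^{\pm1}$. Thus
\begin{equation}\label{deg}
[\Q(x):\Q]\le2+\#F .
\end{equation}
There are two cases.

1. Suppose that $ab(a+b)=0$. After an automorphism of $X$ we have $u=\pm t^a$. Then $\#F=1$, and $x$ is a root of unity of degree at most three. Its order is $2$, $3$, $4$ or $6$.

2. Suppose that $ab(a+b)\ne0$. Then $0,1,\infty$ are zeros or poles of $u$, so $F$ is empty and $x$ has degree at most two. For a finite place $v$, the vector $(v(x),v(1-x))$ has one of the forms $(r,0)$, $(0,r)$, $(r,r)$. It is orthogonal to $(a,b)$, so $r=0$. Hence $x$ and $1-x$ are units. This is impossible for rational $x$. So the minimal polynomial of $x$ is a monic quadratic with values $\pm1$ at $0$ and $1$:
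$$
t^2-t+1,\qquad t^2-3t+1,\qquad t^2+t-1,\qquad t^2-t-1 .
$$
The roots of the first are $\omega^{\pm1}$. The roots of the other three form the orbit of $\varphi^{-1}$.

\paragraph{The 23 points are exceptional.} Let $\fu$ have a basis $e,a_1,a_2,a_3,c$, of degrees $1,1,2,3,3$, with nonzero brackets $[e,a_1]=a_2$ and $[e,a_2]=a_3$. Set
$$
P=\exp\Bigl(\frac{\zeta(3)}{(2\pi i)^3}\,c-\sum_{j=1}^3\frac{\Li_j(t)}{(2\pi i)^j}\,a_j\Bigr)\exp\Bigl(\frac{\log t}{2\pi i}\,e\Bigr).
$$
The monodromy around $0$ and $1$ is right multiplication by $\exp e$ and $\exp a_1$, so this is a Tate variation. By Lemma \ref{group}ii), the algebra $\fu_X$ contains $e$ and $a_1$, and is not killed by the character dual to $c$. Hence $U_X=U$.

Let $x$ be a root of unity of order $2,3,4$ or $6$. By (\ref{tri}), the periods at its conjugates lie in the subgroup whose Lie algebra is spanned by $a_1$, $a_2$ and $c-qa_3$. This subgroup has codimension two.

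Let $x=\varphi^{-1}$. Its conjugate is $-\varphi$. Pass to the three dimensional quotient by $a_3$ and $c$. There
$$
\exp\bigl(s(e+2a_1)\bigr)=\exp(2sa_1+s^2a_2)\exp(se).
$$
At both conjugates $1-t=t^2$. So by (\ref{landen}) the period is represented by this element, with $s=\log|t|/2\pi i$. The image of $U_x$ therefore has codimension at least two.

The group $S_3$ preserves $V$, and hence the set of exceptional points. \qed

\subsection{Proof of Corollary \ref{indep}}

A polynomial relation involves words and multiple zeta values of weight at most some $n$. Take the space spanned by the paths from the tangential base point at $0$ to $t$, truncated at length $n$. Add to it the constant variation given in the same way by the paths from $0$ to $1$. The sum is a Tate variation with $\kappa$ valued in $V$, and its fibers at algebraic points are motivic \cite{DG}.

Its connection form is left multiplication by $e_0\,d\log t+e_1\,d\log(1-t)$ on the first summand, and is zero on the second. So $U_X$ contains the free nilpotent group $\Pi$ of class $n$ on $e_0,e_1$. By Theorem \ref{A} and Lemma \ref{one}, the motivic Galois group at $x$ contains $[\Pi,\Pi]$.

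An element $g\in[\Pi,\Pi]$ sends the truncated series $L(x)$ to $gL(x)$. It fixes $2\pi i$, the two logarithms, and the multiple zeta values of weight at most $n$. The coefficients of the Lyndon words of lengths $2,\dots,n$ identify any coset of $[\Pi,\Pi]$ in $\Pi$ with an affine space. So a polynomial relation between the $L_w(x)$, with coefficients fixed by $[\Pi,\Pi]$, holds on the whole of this affine space, and is zero. \qed

\section{Arbitrary curves}

On a general curve the locus $|u|=|y|=1$ may contain arcs. Proposition \ref{main} then does not bound the degree of $x$. It says instead that nearly all conjugates of $x$ lie on these arcs. We show that this is incompatible with equidistribution. Fix one embedding $\sigma$, and extend it to $\overline k$.

\subsection{Tempered pairs}

\begin{lemma}\label{bound}
The numbers $n_\sigma(u,y)$, for $u,y\in V$ with $u$ a nonconstant unit, are bounded by a constant $B$.
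\end{lemma}

\begin{proof}
The form $d\log u$ has at most $2g-2+\#D$ zeros, counted with multiplicity, where $g$ is the genus. So the number of points of $\widetilde\Gamma$ over $D$ and over the ramification points is bounded. It remains to bound the number of components of
$$
\{z\in X_\sigma\ :\ \log|u(z)|=\log|y(z)|=0,\ \ d\log u(z)\ne0\}.
$$
As $(u,y)$ runs through $V_\R^2$, these sets form a family definable in $\R_{\exp}$. This structure is o-minimal by Wilkie's theorem \cite{W}, so the number of components is bounded.
\end{proof}

Put $\langle f,f'\rangle=\sum_{p\in D}\ord_p(f)\,\ord_p(f')$.

\begin{lemma}\label{compact}
The set of tempered pairs in $V_\R$ which are orthonormal for $\langle\ ,\ \rangle$ is compact.
\end{lemma}

\begin{proof}
The set is closed. Write $V=V_0\oplus V_1$, where $V_0$ is the space of constants. The form is positive definite on $V_1\otimes\R$. Decompose $u=u_0+u_1$ and $y=y_0+y_1$ accordingly. Then $u_1$ and $y_1$ are bounded, and (\ref{tame}) reads
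$$
\ord_p(u_1)\,y_0-\ord_p(y_1)\,u_0=\ord_p(y_1)\,\ell_p(u_1)-\ord_p(u_1)\,\ell_p(y_1).
$$
The right hand side stays in a bounded subset of a fixed finite dimensional space. Multiplying by $\ord_p(u_1)$ and summing over $p$, we bound $y_0$. Using $\ord_p(y_1)$ instead, we bound $u_0$.
\end{proof}

\begin{lemma}\label{max}
For any tempered pair $u,y\in V_\R$ there is a point of $X_\sigma$ at which $|u|=1$ and $|y|\ne1$.
\end{lemma}

\begin{proof}
The functions $a=\log|u|$ and $b=\log|y|$ are harmonic on $X_\sigma$. Near $p\in D$ we have
$$
a=\mu_p\log|z_p|+a_p+o(1),\qquad b=\nu_p\log|z_p|+b_p+o(1).
$$
By (\ref{tame}), $\mu_pb_p=\nu_pa_p$. Suppose that $b$ vanishes wherever $a$ does.

If $\mu_p=0$ and $\nu_p\ne0$, then $a_p=0$. A harmonic function has no isolated zeros, so the zeros of $a$ accumulate at $p$. But $|b|\to\infty$ there, a contradiction. So both functions are harmonic at every $p$ with $\mu_p=0$.

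Let $c$ be the maximum of $\nu_p/\mu_p$ over the points with $\mu_p\ne0$, attained at $p_0$. Changing the signs of both $u$ and $y$ if necessary, assume that $\mu_{p_0}<0$. Then $p_0$ belongs to the open set $\Omega=\{0<a\le+\infty\}\subset\overline X_\sigma$. The function $G=ca-b$ vanishes on the boundary of $\Omega$. At a point $p\in\Omega$ with $\mu_p\neq0$,
$$
G=(c-\nu_p/\mu_p)\,a+o(1).
$$
So either $G\to+\infty$ at $p$, or $G$ is harmonic at $p$ and vanishes there. Thus $G$ is superharmonic on $\Omega$, and $G\ge0$ by the minimum principle.

Since $G(p_0)=0$, the function $G$ vanishes near $p_0$, and hence on all of $X_\sigma$. So the divisors of $u$ and $y$ are proportional, a contradiction.
\end{proof}

\subsection{Heights with real exponents}

For $f\in V_\R$ and $x\in X(\overline k)$ put
$$
h_f(x)=\frac1{[k(x):\Q]}\sum_vn_v\log^+|f(x)|_v,\qquad\deg f=\frac12\sum_{p\in D}|\ord_pf| .
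$$
Here $v$ runs through the places of $k(x)$, and the $n_v$ are the local degrees. By the product formula, $f\mapsto h_f(x)$ is a seminorm. It vanishes on $V_x\otimes\R$.

Fix a norm on $V_\R$, and a height $h\ge1$ on $\overline X$ attached to a divisor of degree one. Then there is a constant $C$ such that
\begin{equation}\label{height}
h_f(x)\le C\|f\|\,h(x),\qquad\quad h_f(x)/h(x)\to\deg f\ \ \mbox{as}\ \ h(x)\to\infty .
\end{equation}
Indeed, for a unit $f$ the second statement is the usual comparison of heights on a curve. The first follows by choosing a basis of units. It then extends the second to $V_\R$.

We use the following theorem of Yuan and Zhang \cite[Theorem 5.4.3]{YZ}, stated here for curves.

\vskip 2mm
{\it Let $\overline L$ be a nef adelic line bundle of positive degree on a quasi-projective curve $X$ over a number field, with $\overline L^2=0$. Let $x_n$ be distinct points with $h_{\overline L}(x_n)\to0$. Then at every place the Galois orbits of the $x_n$ are equidistributed for the normalised curvature measure of $\overline L$.}

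\begin{lemma}\label{equi}
Let $u\in V_\R$ have $\deg u>0$, and let $x_n$ be distinct points with $h_u(x_n)\to0$. Let $O\subset X_\sigma$ be an open set which meets $\{|u|=1\}$. Then the proportion of the conjugates of $x_n$ in $X_\sigma$ which lie in $O$ has a positive lower limit.
\end{lemma}

\begin{proof}
For $f\in V$, let $\overline L_f$ be the trivial bundle on $X$ with the metrics $-\log\|1\|_v=\log^+|f|_v$. A multiple of it is a pull back of ${\cal O}(1)$ on $\PP^1_\Z$ with its canonical metric. So $\overline L_f$ is nef, has degree $\deg f$, and satisfies $\overline L_f^2=0$.

Let $f_i$ be a basis of $V$ consisting of units. At all places,
$$
\bigl|\log^+|f|_v-\log^+|f'|_v\bigr|\le C'\|f-f'\|\sum_i\bigl|\log|f_i|_v\bigr| .
$$
On an integral model of $X$ where the $f_i$ are invertible, the last sum is bounded by a multiple of the Green function of a boundary divisor. So as $f\to u$ the $\overline L_f$ converge in the boundary topology of \cite{YZ}. The limit $\overline L_u$ is nef, has degree $\deg u$, and satisfies $\overline L_u^2=0$.

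Its height is proportional to $h_u$, and its curvature on $X_\sigma$ is $dd^c\log^+|u|$. By the maximum principle, $\log^+|u|$ is not harmonic near any zero of $\log|u|$. So $O$ has positive measure, and the theorem of Yuan and Zhang gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

If $V$ consists of constants, then $V_x=0$ for all $x$, and by Lemma \ref{one} there are no exceptional points. Otherwise a basis of units maps $X$, with finite fibers, to a curve in a torus which lies in no proper algebraic subgroup. Maurin's theorem \cite{M} says that such a curve over $\overline\Q$ has only finitely many points in the union of the algebraic subgroups of codimension two. So $\dim V_x\le1$ for all but finitely many $x$.

Suppose that there are infinitely many distinct exceptional points $x_n$ with $\dim V_{x_n}\le1$. Proposition \ref{main} and Lemma \ref{bound} give tempered pairs $(u_n,y_n)$ with two properties:

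\begin{enumerate}
\item $h_{u_n}(x_n)=0$.
\item $|y_n|=1$ at all but at most $B$ conjugates of $x_n$ in $X_\sigma$.
\end{enumerate}

Rescale $u_n$ and $y_n$, and add to $y_n$ a real multiple of $u_n$, to make the pair orthonormal. It remains tempered and keeps both properties. By Lemma \ref{compact} we may assume that $(u_n,y_n)$ converges to a tempered pair $(u,y)$.

By (\ref{height}),
$$
h_u(x_n)\le C\|u-u_n\|\,h(x_n)=o(h(x_n)).
$$
Since $\deg u>0$, the second part of (\ref{height}) shows that the heights $h(x_n)$ are bounded. Hence $h_u(x_n)\to0$, and $[k(x_n):k]\to\infty$ by Northcott's theorem.

By Lemma \ref{max} there is a relatively compact open set $O\subset X_\sigma$ which meets $\{|u|=1\}$, and on whose closure $|y|\ne1$. For large $n$ we have $|y_n|\ne1$ on $O$. So $O$ contains at most $B$ conjugates of $x_n$. Their proportion tends to zero, which contradicts Lemma \ref{equi}. \qed

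\paragraph{Proof of Corollary \ref{ladder}.} Let $V$ be spanned by the $f_i$ and the $1-f_i$, and let $E$ be the set of $V$-exceptional points. Given $m$, take the direct sum of the pull backs of the $m$-logarithm variation by the $f_i$. The element $\sum n_i\{f_i\}_m$ is a linear functional on $\fu_{X,m}$. By assumption it vanishes on $\fu_{x,m}$. For $x\notin E$ these two spaces coincide, by Lemma \ref{one}.

So at every complex point the corresponding framed Hodge--Tate structure is zero modulo products. Its real period is a nonzero multiple of $\sum n_i{\cal L}_m(f_i)$, by Beilinson and Deligne \cite{BD}. \qed

\end{document}
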